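\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ad}{Ad}
\newtheorem{mthm}{Theorem}\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
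\newtheorem{rem}[thm]{Remark}\newtheorem*{conv}{Convention}

\begin{document}
\title[Maps from compact K\"ahler manifolds to $\cA_g$]{Continuous maps from compact K\"ahler manifolds to the moduli space of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the sharp bounds for compact subvarieties of $\cA_g$ are topological.
Every continuous map from a compact K\"ahler manifold to $\cA_g$ kills the tautological classes of degree larger than $\max(g-1,\lfloor\lfloor g/2\rfloor^2/4\rfloor)$, and those of degree larger than $g-1$ if its monodromy is Zariski dense.
The same bounds hold for compact period images of integral variations of Hodge structure of rank $2g$ and any odd weight.
We also determine the maximal Shafarevich dimension of an integral symplectic local system with semisimple monodromy group.
\end{abstract}
\maketitle

\section{Introduction}

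\subsection{From compact subvarieties to continuous maps}
Let $\cA_g=\Sp_{2g}(\ZZ)\backslash\cH_g$ be the moduli orbifold of complex principally polarized abelian varieties of dimension $g$. Improving on Keel and Sadun \cite{KS}, Grushevsky, Mondello, Salvati Manni and Tsimerman \cite[Theorems A and B]{GMST} proved that the largest dimension of a compact subvariety of $\cA_g$ is
\[
m(g):=\max\left(g-1,\left\lfloor\frac{\lfloor g/2\rfloor^2}{4}\right\rfloor\right),
\]
and that the largest dimension of a Hodge-generic one is $g-1$.

Denote by $\lambda_i$ the Chern classes of the Hodge bundle. A \emph{tautological class of degree $d$} is a polynomial in the $\lambda_i$ lying in $H^{2d}(\cA_g,\QQ)$. Since $\lambda_1$ is ample, the first bound says precisely that every \emph{holomorphic} map from a projective manifold to $\cA_g$ kills the tautological classes of degree larger than $m(g)$.

In this paper we remove the holomorphicity hypothesis from both theorems, without changing the constants. Up to homotopy, a continuous orbifold map $f:X\to\cA_g$ is an arbitrary homomorphism $\rho:\pi_1(X)\to\Sp_{2g}(\ZZ)$, its \emph{monodromy}. The classes $\lambda_i(\rho):=f^*\lambda_i$ are the Chern classes of the associated real symplectic vector bundle, so they are also defined for representations in $\Sp_{2g}(\RR)$.

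\begin{conv}
Manifolds are connected, and $\widetilde X$ is the universal cover of $X$. A \emph{cover} of a compact K\"ahler manifold is a generically finite surjection from another one. Pull-back to a cover is injective on rational cohomology. An \emph{integral} representation is a rational representation that preserves a lattice.
\end{conv}

\subsection{Maps with Zariski dense monodromy}
A positive-dimensional subvariety of $\cA_g$ is Hodge-generic exactly when its monodromy is Zariski dense \cite{And}. Thus our first result contains \cite[Theorem A]{GMST}.

\begin{mthm}\label{A}
Let $X$ be a compact K\"ahler manifold, and let $f:X\to\cA_g$ be a continuous map with Zariski dense monodromy. Then $f^*$ vanishes on all tautological classes of degree larger than $g-1$.
\end{mthm}

\subsection{Arbitrary maps}
The second result makes no assumption on the monodromy.

\begin{mthm}\label{B}
Let $X$ be a compact K\"ahler manifold, and let $f:X\to\cA_g$ be any continuous map. Then $f^*$ vanishes on all tautological classes of degree larger than $m(g)$.
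\end{mthm}

Both theorems are optimal for every $g$, by the holomorphic examples of \cite{GMST}. By contrast, the tautological ring of $\cA_g$ itself extends up to degree $g(g-1)/2$, see \cite{vdG}.

\subsection{Local systems and variations of higher weight}
We also bound a geometric invariant. The \emph{Shafarevich dimension} $\sd(\rho)$ is the least dimension of a projective manifold $Y$ such that, on some cover $X'$ of $X$, the representation $\rho$ is pulled back by a holomorphic map $X'\to Y$. We say that $\rho$ has \emph{semisimple monodromy group} if the identity component of the Zariski closure of its image is semisimple. We say that $\rho$ is \emph{of Hodge type} if it underlies a polarizable complex variation of Hodge structure. Put
\[
M(g):=\begin{cases} g&\text{if } g\le 17,\\ \lfloor g^2/16\rfloor&\text{if $g\ge18$ is even},\\ \lfloor (g-1)^2/16\rfloor+1&\text{if $g\ge19$ is odd}.\end{cases}
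\]

\begin{mthm}\label{C}
Let $X$ range over all compact K\"ahler manifolds, and let $\rho:\pi_1(X)\to\Sp_{2g}(\ZZ)$ range over all representations with semisimple monodromy group.
\begin{itemize}
\item[(i)] The maximum of $\sd(\rho)$ is $M(g)$.
\item[(ii)] Among representations of Hodge type the maximum is $m(g)$, and among Zariski dense representations of Hodge type it is $g-1$.
\item[(iii)] Suppose that $g\ge18$ is even and $\sd(\rho)=M(g)$. Then, on a finite \'etale cover of $X$, the map to $\cA_g$ is homotopic to a holomorphic or antiholomorphic map onto a compact totally geodesic subvariety of dimension $m(g)$.
\end{itemize}
\end{mthm}

\begin{table}[ht]
$\begin{array}{|l||rrr|rrrr|r|}\hline
g&3&4&15&16&17&18&19&100\\\hline
\text{Theorem A}&2&3&14&15&16&17&18&99\\
\text{Theorem B}&2&3&14&16&16&20&20&625\\
\text{Theorem C(i)}&3&4&15&16&17&20&21&625\\
g(g-1)/2&3&6&105&120&136&153&171&4950\\\hline
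\end{array}$
\medskip
\caption{The sharp bounds, and the top tautological degree.}
\end{table}

\begin{rem}
By commensurability, the bounds hold for all integral symplectic representations. A polarized integral variation of Hodge structure has semisimple monodromy group, and its period map is constant on connected compact subvarieties with trivial monodromy. So, over a compact K\"ahler base, a variation of rank $2g$ and \emph{any odd weight} has period image of dimension at most $m(g)$. The case of weight one is \cite[Theorem B]{GMST}.
\end{rem}

\begin{rem}
There is no bound for $\sd(\rho)$ without semisimplicity. If $X$ is a simple abelian variety and $\rho$ has infinite cyclic image, then $\sd(\rho)=\dim X$.
\end{rem}

\begin{rem}
One question is left open. For Zariski dense $\rho$ not of Hodge type, we prove only $\sd(\rho)\le g$. Equality occurs for $g=1$, and we do not know whether it occurs for any $g\ge2$. Theorem \ref{A} holds in either case.
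\end{rem}

\subsection{Idea of the proof of Theorem \ref{A}}
The essential case is that of a projective manifold $X$ of dimension $g$. Since $\rho$ is integral, its Euler class $\lambda_g(\rho)$ vanishes \cite{Sul}. We show that this forces all Chern numbers of $\rho$ to vanish.

Scaling the Higgs field to zero deforms $\rho$ to a variation of Hodge structure with the same Chern classes. This variation need not be integral or Zariski dense, so the Ax--Schanuel argument of \cite{GMST} does not apply to it. Instead we build a third flat connection $\nabla$, which is Zariski dense and carries a filtration whose graded Higgs bundle is that of the limiting variation. This construction comes from the formality theorems of \cite{GM,Sim92}; on curves it is the conformal limit of \cite{CW}.

Ax--Schanuel for $\nabla$ shows that the limit is the sum of a variation of weight one and a unitary local system. If there is no unitary summand, the Euler number is nonzero, by a positivity argument of the kind used in \cite{KS}. If there is one, integration along a foliation shows that the limiting period map is nowhere immersive, so all Chern numbers vanish.

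\subsection{Structure of the proof of Theorems \ref{B} and \ref{C}}
Each $\QQ$-simple factor of the monodromy group falls under one of three cases.
\begin{itemize}
\item[(i)] \emph{It is not of Hodge type.} Then its Shafarevich dimension is at most the rank. This is due to Zuo \cite{Zuo}, and we include a proof.
\item[(ii)] \emph{It is of Hodge type, of level at least two.} Then Griffiths transversality and Ax--Schanuel give a linear bound. The closest earlier results of this kind are those of Khelifa \cite{Khe}, which build on \cite{BKU} and concern level at least three.
\item[(iii)] \emph{It comes from a Shimura variety.} If this variety is non-compact, we adapt the argument of \cite[Section 4]{GMST}, which uses an idea of \cite{KU}. If it is compact, we use a Hasse principle, as is also done in \cite{GMST}.
\end{itemize}
For local systems of rank two, such an alternative is due to Corlette and Simpson \cite{CS}. We express all bounds through dimensions of adjoint orbits, and add them up by means of the moment map. This replaces Satake's classification, which covers only representations of weight one.

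\subsection{Structure of the paper}
Section \ref{s:prelim} collects the results that we quote. Section \ref{s:simple} treats simple monodromy groups. Theorem \ref{A} is proven in Section \ref{s:euler}. Section \ref{s:compact} contains the estimates for compact Shimura varieties, and Theorems \ref{B} and \ref{C} are proven in Section \ref{s:final}.

\section{Harmonic bundles, big representations, and Ax--Schanuel}\label{s:prelim}

\subsection{Harmonic bundles}
On a compact K\"ahler manifold, semisimple local systems correspond to polystable Higgs bundles $(E,\theta)$ with vanishing rational Chern classes. This correspondence is compatible with tensor operations and pull-backs. A harmonic metric splits the flat connection as $D=D'+D''$, where $D''=\bar\partial+\theta$ and $D'=\partial+\theta^*$. We use the following facts from \cite{Sim92,Sim94}.
\begin{itemize}
\item[(H1)] $D'$ and $D''$ anticommute and have square zero. A $D'$-exact and $D''$-closed form is $D'D''$-exact. A $D'$-closed form is the sum of a $D'$-exact form and a harmonic form, and the latter is killed by $D'$ and $D''$.
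\item[(H2)] Let $E'\subset E$ be a Higgs subbundle, with orthogonal projection $\pi$. The Chern form of $\det(E')^{-1}$ is a positive multiple of the semipositive form $y\mapsto|\partial_y\pi|^2+|[\theta(y),\pi]|^2$. In particular, it vanishes if and only if $E'$ is flat.
\item[(H3)] A semisimple local system is of Hodge type if and only if $(E,t\theta)\cong(E,\theta)$ for all $t\in\CC^*$. So this property passes to tensor constructions and direct summands, and it descends along maps that are surjective on $\pi_1$. On a projective manifold, a Zariski dense representation in a reductive group is of Hodge type if its conjugacy class is open.
\item[(H4)] On a projective manifold, the local systems of given rank with nilpotent Higgs field form a compact subset of the character variety.
\end{itemize}

\subsection{Big representations}
A representation of the fundamental group of a projective manifold $X$ is \emph{big} if it has infinite image on a resolution of each positive-dimensional irreducible subvariety through a very general point. In this case $\sd(\rho)=\dim X$.

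\begin{thm}[{\cite[Th\'eor\`eme 1]{CCE}}]\label{t:CCE}
Let $X$ be compact K\"ahler, and let $\rho$ be a linear representation with semisimple monodromy group. After a finite \'etale cover and a modification, $\rho$ is pulled back from a big representation on a projective manifold, by a holomorphic surjection with connected fibers.
\end{thm}

For the rest of this section $X$ is projective, $G$ is a connected almost simple group over a subfield of $\CC$, and $\rho$ is a big Zariski dense representation in the points of $G$ over that field.

\begin{lm}\label{l:restrict}
On a resolution of any positive-dimensional irreducible subvariety through a very general point, $\rho$ is big and Zariski dense.
\end{lm}
\begin{proof}
Resolutions of the subvarieties of $X$ can be arranged in countably many smooth projective families over smooth connected bases. We may discard the families that do not dominate $X$. For the others, the fundamental group of the total space has image of finite index in $\pi_1(X)$, and it normalizes the image of the fundamental group of a fiber. So the Zariski closure of the monodromy of a fiber is an infinite normal subgroup of $G$, hence is $G$. Bigness is inherited by definition.
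\end{proof}

\subsection{Ax--Schanuel}
The following is \cite[Theorem A]{BCFN}, applied to the flat principal $G_\CC$-bundle $\mathcal P\to X$ of $\rho$.

\begin{thm}\label{t:AS}
Let $W\subset\mathcal P$ be an irreducible algebraic subvariety, and let $U$ be an irreducible analytic subset of its intersection with a horizontal leaf. If $\dim W<\dim U+\dim G$, then $U$ projects into a subvariety of $X$ on which the monodromy is not Zariski dense.
\end{thm}

Let $\check\cD$ be a flag variety of $G_\CC$, and let $\varphi:\widetilde X\to\check\cD$ be holomorphic and $\rho$-equivariant. Fix $o\in\check\cD$ and a vector $v$ in a representation of $G_\CC$. Put
\[
O:=G_\CC\cdot v,\qquad \cC:=\{(x,w)\in\widetilde X\times O:(\varphi(x),w)\in G_\CC\cdot(o,v)\}.
\]
Then $\cC$ is a holomorphic fiber bundle over $\widetilde X$. We call the projection $\delta:\cC\to O$ the \emph{developing map}.

\begin{cor}\label{c:develop}
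At every point of $\cC$ over a very general point of $X$, the fiber of $\delta$ has dimension $\max(0,\dim\cC-\dim O)$.
\end{cor}
\begin{proof}
By homogeneity, the fiber is $\varphi^{-1}(Y)$ for an algebraic $Y\subset\check\cD$ of codimension $\dim O-\dim\cC+\dim X$. By GAGA, $\varphi$ defines an equivariant morphism $\mathcal P\to\check\cD$. The preimage of $\overline Y$ has dimension $\dim G+\dim\cC-\dim O$. A branch of the fiber of dimension larger than both $0$ and $\dim\cC-\dim O$ would thus contradict Theorem \ref{t:AS} and Lemma \ref{l:restrict}. The lower bound holds for any holomorphic map of manifolds.
\end{proof}

\section{Representations with simple monodromy group}\label{s:simple}

Let $G=\Res_{K/\QQ}H$ be a $\QQ$-simple adjoint group, with $H$ geometrically simple and $k=[K:\QQ]$. Thus $\fg_\CC=\bigoplus_\sigma\fh_\sigma$, where $\sigma$ runs over the embeddings of $K$. Define
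\[
c(G):=\tfrac12\min\{\dim G_\CC\cdot z: 0\ne z\in\fg_\QQ\}.
\]
The smallest nonzero adjoint orbit of $H_\CC$ is that of a highest root vector. It has dimension $2h^\vee-2$, where $h^\vee$ is the dual Coxeter number \cite{Wan}. Hence
\begin{equation}\label{e:c}
c(G)\ge k(h^\vee-1)\ge k\rk H .
\end{equation}
Here $\rk$ is the absolute rank. For $\mathrm{PGSp}_{2g}$ all three numbers equal $g$.

\begin{thm}\label{t:simple}
Let $X$ be projective, and let $\rho$ be a big Zariski dense representation in an arithmetic subgroup $\Gamma\subset G(\QQ)$. Then one of the following holds.
\begin{itemize}
\item[(i)] $\Ad\rho$ is not of Hodge type, and $\dim X\le\rk H$.
\item[(ii)] $\dim X\le c(G)-1$.
\item[(iii)] $G$ is anisotropic, $K$ is totally real, the symmetric space $\cD$ of $G(\RR)$ is Hermitian, and $\rho$ is induced by a generically finite holomorphic map $X\to\Gamma\backslash\cD$.
\end{itemize}
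\end{thm}

\subsection{Representations not of Hodge type}
If some $\fh_\sigma$ is not of Hodge type, then (i) holds by the following proposition.

\begin{prop}[cf.\ \cite{Zuo}]\label{p:zuo}
Let $H$ be a complex simple adjoint group, and let $\rho:\pi_1(X)\to H$ be big and Zariski dense, with $\Ad\rho$ not of Hodge type. Then $\dim X\le\rk H$.
\end{prop}
\begin{proof}
\emph{Step 1: a non-nilpotent Higgs field.}
By (H3), some irreducible component $R\ni\rho$ of $\Hom(\pi_1(X),H)$ is not a single orbit. Representations with the same adjoint traces as $\rho$ differ from it by an automorphism of $H$, so they form finitely many closed orbits. Thus some adjoint trace is non-constant, hence unbounded, on $R$. A very general $\rho'\in R$ has $\ker\rho'\subset\ker\rho$ and $\Ad\rho'$ irreducible, so it is big and Zariski dense. By (H4) we can choose it so that its adjoint Higgs bundle $(E,\theta)$ is not nilpotent.

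The $\theta(y)$, for $y\in T_xX$, are commuting elements of a Lie algebra isomorphic to $\fh$. So the eigenvalues of $\theta$ span at most $\rk H$ dimensions of $T_x^*X$. It is therefore enough to prove the following, by induction on $n=\dim X$: \emph{for a big Zariski dense representation with non-nilpotent adjoint Higgs field, the eigenvalues span $T^*_xX$ for general $x$.}

After passing to a cover, the distinct eigenvalues are holomorphic $1$-forms $\omega_1,\dots,\omega_l$, and the generalized eigenspaces extend to Higgs subbundles $E_i$. Since $\theta$ is traceless, $l\ge2$. Let $r$ be the generic rank of the $\omega_i$, and suppose that $r<n$. On the open set where the rank is $r$, their common kernel is a foliation $\cF$. Put $\eta=\sqrt{-1}\sum\omega_i\wedge\bar\omega_i$, and fix a K\"ahler form $\kappa$.

\emph{Step 2: the $E_i$ are parallel along $\cF$.}
Let $\Delta$ be the divisor of the determinant of $\bigoplus E_i\to E$. It is nonzero, as $E$ is irreducible. Along each component of $\Delta$ some $\omega_i-\omega_j$ vanishes, as a section of $\Omega_X^1$.

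We claim that $\eta^r$ restricts to zero on such a component. Otherwise, near its general point, $r$ primitives of the eigenvalues give a map to $\CC^r$ that is submersive on the component. The closed form $\omega_i-\omega_j$ is pulled back by this map, and so would vanish identically.

Hence $\int_X[\Delta]\,\eta^r\kappa^{n-r-1}=0$. Since $[\Delta]=-\sum c_1(E_i)$, it follows from (H2) that along $\cF$ the orthogonal projections onto the $E_i$ are parallel and commute with $\theta$.

\emph{Step 3: a first integral.}
Choose a minimal set $J$ such that the fibers $(E_{i,x})_{i\in J}$ fail to be in direct sum at some point $x$. Let $Z$ be the set of such points. By minimality, all $\omega_i$ with $i\in J$ agree at each point of $Z$. So a nonzero holomorphic $1$-form vanishes along $Z$. Dividing the Albanese variety by the abelian subvariety generated by differences of points in the components of $Z$, we get a non-constant map $a:X\to A$ with $a(Z)$ finite.

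Let $u$ be the squared norm of the wedge product map on $\bigotimes_{i\in J}\det E_i$. This smooth function has zero set $Z$, and it is constant along $\cF$ by Step 2. Thus $\chi(u)\eta^r$ is closed for every smooth function $\chi$. For a K\"ahler form $\kappa_A$ on $A$, the form $a^*\kappa_A$ is exact near $Z$. Taking $\chi\ge0$ supported near $0$, with $\chi(0)>0$, we obtain
\[
\int_X\chi(u)\,\eta^r\wedge a^*\kappa_A\wedge\kappa^{n-r-1}=0 .
\]
So $da$ kills $\cF$ on a nonempty open set, and hence everywhere.

Let $X_1$ be a component of a very general fiber of $a$. Then $0<\dim X_1<n$, and the eigenvalues do not span $T^*X_1$. By Lemma \ref{l:restrict} and induction, $\theta|_{X_1}$ is nilpotent, which means that $X_1$ is tangent to $\cF$. By Step 2 the $E_i|_{X_1}$ are then flat, contradicting Lemma \ref{l:restrict}.
\end{proof}

\subsection{Variations of level at least two}
From now on every $\fh_\sigma$ is of Hodge type. The bracket spans the flat sections of $\Hom(\wedge^2\fh_\sigma,\fh_\sigma)$, so it is homogeneous. After a shift of indices, the Hodge decomposition $\fh_\sigma=\bigoplus_p\fh_\sigma^p$ is thus a grading of Lie algebras. We get a period map $\varphi$ to a flag variety, whose differential takes values in degree $-1$.

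Suppose that for some $\sigma$ the top degree is at least $2$. Apply Corollary \ref{c:develop} to the factor $\fh_\sigma$ and a highest root vector $v$, which has top degree. Then $\dim O=2h^\vee-2$ and $\dim\cC\ge\dim X+1$. Let $B$ be the Killing form. Up to sign, the symplectic form of $O$ is the differential of the $1$-form $[z,w]\mapsto B(w,z)$ on $T_wO$. This $1$-form pulls back to zero on $\cC$, since there $z$ has degree at least $-1$. So $\delta$ has rank at most $h^\vee-1$. By Corollary \ref{c:develop} its general fibers are discrete, and
\[
\dim X\le h^\vee-2\le c(G)-1 .
\]

\subsection{Shimura varieties}
Suppose finally that $\fg_\CC=\fg^{-1}_x\oplus\fg^0_x\oplus\fg^1_x$ for $x\in\widetilde X$. The polarization identifies the local systems $\fh_\sigma$ and $\fh_{\bar\sigma}$, so $\sigma=\bar\sigma$ by Zariski density. By Schur's lemma the polarization is a multiple of $B(z,\bar w)$. Hence $\overline{\fg^p_x}=\fg^{-p}_x$, and $(-1)^p$ is a Cartan involution. Thus $\cD$ is Hermitian and $\varphi$ takes values in $\cD\subset\check\cD$. The monodromy is finite on the fibers of $X\to\Gamma\backslash\cD$, so this map is generically finite.

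If $G$ is anisotropic, we are in case (iii). Assume that it is isotropic. For an $\mathfrak{sl}_2$-triple $(e,h,f)$, put $v(\tau):=f+\tau h-\tau^2e$. All these vectors are conjugate to $e$ under $G_\CC$.

\begin{lm}\label{l:sl2}
There are a rational triple $(e,h,f)$ and a point $o\in\cD$ such that $\dim G_\CC\cdot e=2c(G)$ and $v(\sqrt{-1})\in\fg_o^1$.
\end{lm}
\begin{proof}
Let $h$ be the coroot of the highest $\QQ$-root. It grades $\fg=\fg_{-2}\oplus\dots\oplus\fg_2$, and $\fg_2$ is the highest root space. Every nonzero rational $e\in\fg_2$ belongs to a rational triple $(e,h,f)$, so its orbit has dimension $\dim\fg_1+2\dim\fg_2$. Any nonzero rational $z$ has a $G(\QQ)$-conjugate with nonzero component in $\fg_2$. This component is a limit of multiples of conjugates of $z$, so its orbit is no larger than that of $z$. Thus $\dim G_\CC\cdot e=2c(G)$.

We now use Harish-Chandra's strongly orthogonal roots \cite[III.2]{AMRT}. For $o\in\cD$, each real factor has commuting real triples $(e_i,h_i,f_i)$ with $f_i+\sqrt{-1}h_i+e_i\in\fg_o^1$. The $h_i$ span a maximal split Cartan subspace. In the dual basis, the restricted roots are $\pm2\varepsilon_i$, $\pm\varepsilon_i\pm\varepsilon_j$, and possibly $\pm\varepsilon_i$.

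After moving $o$, the component of $h$ in each factor is $\sum a_ih_i$ with $a_1\ge a_2\ge\dots\ge0$. Its eigenvalues are integers with maximum $2$, so $a_1=1$ and $a_i\in\{0,1\}$. Summing the triples with $a_i=1$ over all factors gives a real triple $(e,h,f)$ with $v(\sqrt{-1})\in\fg_o^1$. Since $[\fg_0,e]=\fg_2$, the orbit of $e$ under the connected real centralizer of $h$ is open in $\fg_{2,\RR}$. Moving $o$ again, we can make $e$, and hence $f$, rational.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:simple}]
Suppose that $\dim X\ge c(G)$, and consider the developing map for $o$ and $v=v(\sqrt{-1})$. We have $T_vO=[\fg^0_o,v]\oplus[\fg^{-1}_o,v]$. The summands have equal dimension, because the two maps $\operatorname{ad}v$ are adjoint up to sign. So $\dim\cC=\dim X+c(G)\ge\dim O$. By Corollary \ref{c:develop} and the open mapping theorem, $\delta$ is open near every point over a very general $x$.

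Choose $\gamma_0\in G(\RR)$ with $\gamma_0o=\varphi(x)$, and conjugate the triple by an element of $G(\QQ)$ close to $\gamma_0$. Then $v(\tau)$ lies in the image of $\delta$ for all $\tau$ near $\sqrt{-1}$.

Let $\fs$ be the rational span of the triple, and let $Z=\{x\in\widetilde X:\fs_\CC\cap\fg_x^1\ne0\}$. If $w\neq0$ is in this intersection, then $w,\bar w,[w,\bar w]$ is a basis of $\fs_\CC$, of degrees $1,-1,0$. So the intersection is spanned by $v(\tau(x))$, for a holomorphic function $\tau:Z\to\CC\setminus\RR$. We have just seen that $\tau$ takes uncountably many values.

On the other hand, a generator $\nu$ of $\wedge^3\fs$ has degree zero along $Z$, so its Hodge norm is constant there. Over a compact subset of $\widetilde X$, only finitely many vectors of a lattice have bounded Hodge norm. Hence the stabilizer $\Pi\subset\pi_1(X)$ of $\nu$ acts cocompactly on $Z$. Now $\tau$ induces a holomorphic map from the compact space $\Pi\backslash Z$ to the quotient of $\CC\setminus\RR$ by an arithmetic subgroup of $\operatorname{Aut}(\fs)=\mathrm{PGL}_2(\QQ)$. This quotient is an affine curve, so the image is finite. Then $\tau$ takes countably many values, a contradiction.
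\end{proof}

\section{The Euler number of a real symplectic local system}\label{s:euler}

In this section we prove the following statement, in which $\rho$ need not be integral.

\begin{thm}\label{t:euler}
Let $X$ be projective of dimension $g$, and let $\rho:\pi_1(X)\to\Sp_{2g}(\RR)$ be Zariski dense. If some Chern number of $\rho$ is nonzero, then $\lambda_g(\rho)\ne0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{t:CCE} we may assume that $X$ is projective and $\rho$ is big. Then $\dim X\le g$ by Theorem \ref{t:simple}, and only the case $\dim X=g$ needs an argument. The Euler class $\lambda_g(\rho)$ of an integral local system vanishes rationally \cite{Sul}. So all Chern numbers vanish by Theorem \ref{t:euler}.
\end{proof}

\subsection{The limiting variation}
Let $\rho$ be as in Theorem \ref{t:euler}, with a nonzero Chern number. Let $(E,\theta)$ be its Higgs bundle, with operators $D'_\rho,D''_\rho$ and symplectic form $\psi$. As $\rho$ is real, $E=E^+\oplus E^-$ is a sum of holomorphic Lagrangian subbundles exchanged by $\theta$, and $\lambda_i(\rho)=c_i(E^+)$. Complex conjugation exchanges $E^+$ with $E^-$, and $D'_\rho$ with $D''_\rho$.

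\begin{lm}\label{l:filtration}
There is a finite decreasing $\QQ$-filtration $\Fil^p$ of $E$ by subbundles, self-dual for $\psi$ and compatible with $E^+\oplus E^-$, such that $\theta\Fil^p\subset\Fil^{p-1}\otimes\Omega^1_X$ and the graded Higgs bundle $(\bigoplus E^p,\theta_0)$ is polystable.
\end{lm}
\begin{proof}
Put $G=\Sp_{2g}(\CC)$. We use Simpson's space $R$ of framed semistable $G$-Higgs bundles with vanishing Chern classes \cite[\S\S6, 9]{Sim94}. It has a good quotient by $G$, whose closed orbits are the polystable bundles. The scaling action of $\CC^*$ is linearized, and has limits in the quotient as $t\to0$.

Let $r\in R$ represent $(E,\theta)$, and let $Gr_0$ be the closed orbit over its limit. Replace $R$ by the preimage of a $\CC^*$-stable affine neighborhood of this limit. Let $G\times\CC^*$ act on $R\times\CC$, by $t^2$ on the second factor. The orbit closure of $(r,1)$ then meets the closed invariant set $Gr_0\times\{0\}$. Moreover $(r,1)$ is fixed by the semisimple element $(\iota,-1)$, where $\iota=\pm\sqrt{-1}$ on $E^\pm$.

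By \cite[Theorem 3.4, Corollary 3.5]{Kem}, the stabilizer of $(r,1)$ lies in a parabolic subgroup, each maximal torus of which contains a cocharacter that takes $(r,1)$ into $Gr_0\times\{0\}$ in the limit. So there is such a cocharacter $(\nu(t),t^N)$, with $N>0$, that commutes with $\iota$. The resulting equivariant family over $\CC$ is the Rees bundle of a filtration. Dividing its indices by $N$ gives the lemma.
\end{proof}

Let $D=D'+D''$ be the flat connection of the graded Higgs bundle. We choose its harmonic metric so that the $E^p\cap E^\pm$ are mutually orthogonal. Its curvature is $-[\theta_0,\theta_0^*]$. Since a Chern number of $E^+$ is nonzero,
\begin{equation}\label{e:inj}
y\mapsto\theta_0(y)\text{ is injective on $T_xX$ for general $x$.}
\end{equation}

Identify $E$ with $\bigoplus E^p$ by a smooth splitting compatible with $\psi$ and $E^\pm$. An $(r,s)$-form with values in degree $p$ is said to have \emph{weight} $p+r$. A form with values in $\mathfrak{sp}(E)$ is \emph{even} if its $(r,s)$-components preserve $E^\pm$ for $r$ even, and exchange them for $r$ odd. Thus $D''$ preserves weight and parity, while $D'$ raises the weight by one and reverses the parity. We have
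\[
D''_\rho=D''+\alpha,\qquad D''\alpha+\alpha\wedge\alpha=0,
\]
where $\alpha=\sum_{w>0}\alpha_w$ is an even $1$-form with positive weights.

We can arrange that $D'\alpha=0$. Indeed, suppose that $D'\alpha_{w'}=0$ for $w'<w$. Then $D'\alpha_w$ is $D''$-closed, so by (H1) it equals $D'D''\chi$, with $\chi$ even of weight $w$. Changing the splitting by $\exp\chi$ replaces $\alpha_w$ by $\alpha_w-D''\chi$ and leaves the lower weights alone. There are only finitely many weights.

By (H1) we can now write $\alpha=\xi+D'\phi$, with $\xi$ harmonic, even, and of positive weights. Moreover
\[
\nabla:=D+\alpha=D'+D''_\rho
\]
is a flat symplectic connection. The $\Fil^p$ are holomorphic for $\nabla$, and $\nabla\Fil^p\subset\Fil^{p-1}\otimes\Omega_X^1$.

\subsection{A vanishing lemma}
Let $P\to X$ be a holomorphic map from a compact K\"ahler manifold. Let $\Theta\neq0$ be a smooth closed $(r,r)$-form on $P$, with $r<\dim P$. Assume that, where it is nonzero, $\Theta$ is a positive transverse volume form for a foliation $\cG$ by complex submanifolds of codimension $r$. Let $L$ be a Hermitian holomorphic line bundle on $P$ that is flat on the leaves. An identity holds \emph{on $\cG$} if it holds after restriction to each leaf. The case $\Theta=1$, with a single leaf, is allowed.

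\begin{lm}\label{l:stokes}
Let $s$ be a smooth section of $R\otimes L$, where $R$ is the pull-back of a harmonic bundle on $X$.
\begin{itemize}
\item[(a)] If $D''D's=0$ on $\cG$, then $D's=0$ on $\cG$.
\item[(b)] Suppose that $R$ is graded as above, and that $\beta$ is an $\operatorname{End}R$-valued $1$-form with positive weights. If $(D''+\beta)D's=0$ on $\cG$, then $D's=0$ on $\cG$.
\end{itemize}
\end{lm}
\begin{proof}
(a) On $\cG$ we have $\bar\partial\partial s=-\theta\wedge\theta^*s$. So on $\cG$ the $(1,1)$-part of $-\sqrt{-1}\,d\langle\partial s,s\rangle$ is the semipositive form $y\mapsto|\partial_ys|^2+|\theta(y)^*s|^2$. Multiply by $\Theta$ and a power of a K\"ahler form, and apply Stokes' theorem.

(b) Otherwise, let $s_p$ be the component of lowest degree with $D's_p\ne0$ on $\cG$. The part of weight $p+1$ of the equation reads $D''D's_p=0$ on $\cG$, contradicting (a).
\end{proof}

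\subsection{Ax--Schanuel for the auxiliary connection}

\begin{lm}
The monodromy of $\nabla$ is Zariski dense and big.
\end{lm}
\begin{proof}
By Chevalley's theorem, its Zariski closure is the stabilizer of a line in a representation of $\Sp_{2g}$. This line gives a flat line subbundle of the associated bundle $R$. A flat line bundle is a unitary one $\Lambda$ twisted by a holomorphic $1$-form $\omega$. So we get a nowhere vanishing section $s$ of $R\otimes\Lambda^{-1}$ with $(D+\alpha-\omega)s=0$.

Applying $D'$ gives $(D''+\alpha-\omega)D's=0$. By Lemma \ref{l:stokes}(b) we get $D's=0$, and so $(D''_\rho-\omega)s=0$. Thus $s$ spans a Higgs subbundle of degree zero for $\rho$, which is flat by (H2). Since $\rho$ is Zariski dense, the line is fixed by $\Sp_{2g}$.

Next consider a curve through a point where \eqref{e:inj} holds. By (H2), some Higgs subbundle $\bigoplus_{q<p}E^q$ has negative degree on it. Then $\Fil^p$ has positive degree, so $\nabla$ cannot have finite monodromy on this curve.
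\end{proof}

Let $I\subset E$ be a nonzero isotropic subbundle that is holomorphic for $\nabla$. Apply Corollary \ref{c:develop} to an isotropic Grassmannian, with $O=\CC^{2g}\setminus0$. Then $\cC$ is the complement of the zero section in $I$ over $\widetilde X$, and $\dim\cC\le2g$. We obtain:
\begin{itemize}
\item[$(\dagger)$] $I$ has no nonzero $\nabla$-flat section along a germ of a curve through a very general point of $X$.
\end{itemize}

Let $j$ be the top degree of $E$. If $j>\frac12$, then $I=\Fil^j$ satisfies $\psi(\nabla I,I)=0$. Its developing map then kills the form $\psi(dv,v)$, so it has rank at most $g<\dim\cC$. This contradicts $(\dagger)$. By self-duality, \emph{all degrees lie in $[-\frac12,\frac12]$.}

Consequently, each stable summand of the graded Higgs bundle either has zero Higgs field and is unitary, or lives in degrees $\pm\frac12$. We can therefore write
\[
E^+=F_+\oplus F_-^*\oplus U,\qquad E^-=F_+^*\oplus F_-\oplus U^*.
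\]
Here $U\oplus U^*$ is the sum of the unitary summands, and $F_\pm$ has degree $\frac12$. The $\psi$-dual $F_\pm^*$ has degree $-\frac12$, and the only nonzero components of $\theta_0$ map $F_\pm$ to $F_\pm^*$. Let $\mathsf H$ be the $D$-flat Hermitian form obtained from the harmonic metric by changing its sign on $F_\pm^*$.

We shall use the following observation. Let $S$ be one of $F_+$, $F_-$, $F_+\oplus F_-$, or a graded piece of $U^*$. Let $\PP(S)$ be its bundle of lines, and $L$ the tautological line bundle. Flat trivializations for $D$ give local holomorphic maps $\PP(S)\to\PP^{2g-1}$. The form $c_1(L)$ is pulled back from the indefinite K\"ahler form defined by $\mathsf H$. At $(x,[v])$ the image of the differential is $S_x/\CC v\oplus\theta_0(T_xX)v$. These summands are orthogonal, and $\mathsf H$ is positive on the first and negative on the second. So, if $r$ is the generic rank, then for a suitable sign
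\begin{equation}\label{e:volume}
\Theta_1:=\pm c_1(L)^r
\end{equation}
is a positive transverse volume form for the fibers of these maps, wherever the rank is $r$. It vanishes elsewhere.

\begin{proof}[Proof of Theorem \ref{t:euler} when $U=0$]
Put $F=F_+\oplus F_-=\Fil^{1/2}$. By $(\dagger)$, the developing map of $F$ for $\nabla$ has generic rank $2g$. Since $\alpha$ preserves $F$, this says that $y\mapsto\theta_0(y)v$ is bijective for general $x$ and $v\in F_x$. By \eqref{e:volume}, $\int_{\PP(F)}c_1(L)^{2g-1}\ne0$. This Segre number equals $\pm c_g(F)$, because $c(F)c(F^*)=c(E)=1$. Finally $\lambda_g(\rho)=c_g(F_+\oplus F_-^*)=\pm c_g(F)$.
\end{proof}

\subsection{Excluding unitary summands}
Suppose now that $U\ne0$. By \eqref{e:inj} and symmetry we may assume $F_+\ne0$. Put $S_+=F_+$. Put $S_-=F_-$ if this is nonzero, and otherwise let $S_-$ be the piece of $U^*$ of highest degree.

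Thus $S_\pm$ lies in the highest degree of $E^\pm$. The component $\xi^{0,1}$ preserves $E^\pm$ and raises degrees, so it kills $S_\pm$. Using also the parity and the weights of $\xi^{1,0}$, we find that $\xi v$ is a $(1,0)$-form with values in $F_-\oplus U^*$ for $v\in S_+$, and in $F_+\oplus U$ for $v\in S_-$.

\begin{lm}\label{l:cyclic}
For $(x,[v])$ in a dense open subset of $\PP(S_\pm)$, the map
\[
T_xX\longrightarrow E_x^\mp,\qquad y\longmapsto\theta_0(y)v+\xi(y)v
\]
is bijective.
\end{lm}
\begin{proof}
The two terms lie in complementary summands of $E^\mp$. All data are real analytic, so if the lemma fails, the two terms have a common kernel at every point of $P=\PP(S_\pm)$.

Regard $v$ as the tautological section of $E\otimes L^{-1}$. The foliation $\cG_1$ defined by \eqref{e:volume} projects isomorphically to $\{y:\theta_0(y)v=0\}$. On $\cG_1$ the bundle $L$ is flat and $Dv=0$. Separating weights, $D'v=D''v=0$ there.

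On $\cG_1$ the $(1,0)$-form $\xi v$ is closed, so it is locally the differential of a holomorphic map. The form $\eta=\sqrt{-1}\,\mathsf H(\xi v,\xi v)$ is semipositive, and closed on $\cG_1$. Let $l$ be its generic rank on $\cG_1$. Then $\Theta=\Theta_1\wedge\eta^l$ is closed, and defines a foliation $\cG$ of positive dimension as in Lemma \ref{l:stokes}. Its leaves are immersed in $X$, and on $\cG$ we have $D'v=D''v=\xi v=0$.

Hence on $\cG$ we have $D''_\rho v=\alpha v=D'(\phi v)$. Since $(D''_\rho)^2=0$, Lemma \ref{l:stokes}(b) applies to $\phi v$ and gives $\alpha v=0$. So
\[
D''_\rho v=0\quad\text{and}\quad\nabla v=0\qquad\text{on }\cG .
\]
If $S_\pm=F_\pm$, this contradicts $(\dagger)$ for $I=\Fil^{1/2}$.

It remains to consider $S_-\subset U^*$, with $F_-=0$. Lemma \ref{l:stokes}(a), applied to the harmonic bundle of $\rho$, gives $D'_\rho v=0$ on $\cG$. So the conjugate $\bar v$ for the real structure of $\rho$ is a nowhere vanishing section of $E^+\otimes L$ with $(D''+\alpha)\bar v=0$ on $\cG$. Applying $D'$ and Lemma \ref{l:stokes}(b) gives $D'\bar v=0$, and hence $\nabla\bar v=0$ on $\cG$. But $E^+=F_+\oplus U$ is killed by $\theta_0^*$ and preserved by $\alpha^{0,1}$, so it is holomorphic for $\nabla$. This contradicts $(\dagger)$ for $I=E^+$.
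\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:euler}]
Choose $x$ satisfying \eqref{e:inj}, and $v_\pm\in S_{\pm,x}$ satisfying Lemma \ref{l:cyclic}. The $(2,0)$-part of $D''\xi=0$ says that $[\theta_0(z),\xi(y)]=[\theta_0(y),\xi(z)]$ for $y,z\in T_xX$. So whenever $\theta_0(y)v=0$ and $\xi(y)v\in U\oplus U^*$, we have
\begin{equation}\label{e:comm}
\xi(y)\theta_0(z)v+\theta_0(y)\xi(z)v=0\qquad\text{for all }z .
\end{equation}

Since $U\neq0$, Lemma \ref{l:cyclic} provides $y\ne0$ with $\theta_0(y)v_+=0$ and $\xi(y)v_+\in U^*$. As $z$ varies, $(\theta_0(z)v_+,\xi(z)v_+)$ takes all values in $F_+^*\times(F_-\oplus U^*)$. Thus \eqref{e:comm} gives
\[
\xi(y)F_+^*=0,\qquad\theta_0(y)F_-=0 .
\]
As $\xi(y)\in\mathfrak{sp}(E)$, the first equality shows that $\xi(y)v_-$ is $\psi$-orthogonal to $F_+^*$, so it lies in $U$. By the second, $\theta_0(y)v_-=0$. Hence \eqref{e:comm} applies to $v_-$, and gives in the same way $\theta_0(y)F_+=0$. Thus $\theta_0(y)=0$, contradicting \eqref{e:inj}. So $U=0$, and this case was settled above.
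\end{proof}

\section{Estimates for compact Shimura varieties}\label{s:compact}

\subsection{Numerical properties}
Put $q(n)=\lfloor n^2/4\rfloor$ and $\epsilon(n)=\max(0,q(n)-2n)$. Then $M(g)=g+\epsilon(\lfloor g/2\rfloor)$, which is strictly increasing. For $g\geq1$ we have $m(g)=M(g)$ if $g\ge16$ is even, and $m(g)=M(g)-1$ otherwise.

\begin{lm}\label{l:num}\
\begin{itemize}
\item[(a)] $M$ and $m$ are superadditive. If $M(a)+M(b)=M(a+b)>a+b$, then $\min(a,b)\le1$.
\item[(b)] For $k,n\ge1$ we have $(k-1)q(n)\le m(kn)$. If $k\ne2$, then $(k-1)q(n)<M(kn)$.
\end{itemize}
\end{lm}
\begin{proof}
(a) The function $\epsilon$ is convex and nondecreasing, with $\epsilon(0)=\epsilon(1)=0$. So $\epsilon(i+j)\ge\epsilon(i)+\epsilon(j)$, strictly if $i,j\ge1$ and $\epsilon(i+j)>0$. This gives the assertions on $M$. The assertion on $m$ follows from the comparison above.

(b) The cases $k=1,2$ are immediate. For $k\ge3$ and $g=kn$ we have $(k-1)q(n)\le g^2/18$. This is less than $g$ if $g\le17$. For $g=18,19$ its integer part is $18,20$ respectively. For $g\ge20$ it is less than $((g-1)^2-4)/16\le m(g)$.
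\end{proof}

\subsection{The Hasse principle}
A semisimple group over a number field has a parabolic subgroup of a given type if it has one over every completion \cite[Satz 4.3.3]{Har}. For the local types we use the tables of \cite{Tit}.

\begin{prop}\label{p:compact}
Let $G=\Res_{K/\QQ}H$ and $\cD=\prod_\sigma\cD_\sigma$ be as in Theorem \ref{t:simple}(iii). Let $z\ne0$ be a rational element whose $G_\CC$-orbit has dimension $2kp$. Then either $\dim\cD\le M(kp)$, or the following holds:
\begin{itemize}
\item[$(*)$] $H$ has type $A_{n-1}$ with $n\ge4$, we have $p=n-1$, and $G(\RR)$ has a compact factor. In particular $\dim\cD\le(k-1)q(n)$.
\end{itemize}
\end{prop}
\begin{proof}
By Lemma \ref{l:num}(b), the first alternative holds if $\dim\cD\le kp$ or $\dim\cD\le(k-1)q(p)$. Since $G$ is anisotropic, $z$ is semisimple. So $p$ is the dimension of a nontrivial flag variety of $H_\CC$.

\emph{Types $A_1,A_2,B_r,C_2,D_4,E_6,E_7$.} Here the Hermitian flag varieties have the smallest dimension among all nontrivial flag varieties. So $\dim\cD\le kp$.

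\emph{Types $C_r$ with $r\ge3$, and $D_r$ with $r\ge5$.} The maximal parabolic of the second node exists at all finite places and all non-compact Hermitian real places. So some real place is compact. In type $C_r$ we have $p\ge2r-1$ and $\dim\cD_\sigma\le r(r+1)/2$. In type $D_r$ we have $p\ge2r-2$ and $\dim\cD_\sigma\le r(r-1)/2$. In both cases $\dim\cD\le(k-1)q(p)$.

\emph{Type $A_{n-1}$ with $n\ge4$.} The group $H$ comes from a Hermitian form of rank $r$ over a division algebra of degree $d$ over a CM field, with $n=rd$. If the eigenvalues of $z\in\mathfrak{sl}_n$ have multiplicities $n_i$, then $2p=n^2-\sum n_i^2$. If all $n_i\le n/2$, then $p\ge n^2/4$ and $\dim\cD\le kp$.

Otherwise $n/2<n_1<n$. The corresponding eigenvalue is Galois invariant, so it lies in the CM field, and $d$ divides $n_1$. Hence $r\ge3$ and $p\ge n_1(n-n_1)\ge d(n-d)$. At a finite place, $H$ is either an inner form of index dividing $d$, or a unitary group of Witt index at least $(n-2)/2\ge d$. So the parabolic of the nodes $\{d,n-d\}$ exists at all finite places. Thus some real place $\sigma$ has signature $(a,n-a)$ with $a<d$.

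If $d=1$, this place is compact. Then either $(*)$ holds, or $p\ge n$ and $\dim\cD\le(k-1)q(p)$. If $d\ge2$, then $p\ge2(n-2)\ge8$ and $\dim\cD\le p-1+(k-1)q(n)$. This suffices for $k=1$. For $k\geq 2$ we use
\[
p-1+q(n)\le\frac{p^2}{16}+\frac{3p}2\le\frac{p^2}4,
\]
which gives $\dim\cD\le(k-1)q(p)$.
\end{proof}

\section{Symplectic local systems of maximal dimension}\label{s:final}

\subsection{Decomposing the representation}

\begin{prop}\label{p:decomp}
Let $X$ be compact K\"ahler, and let $(V,\psi)$ be an integral symplectic representation with semisimple monodromy group. On a finite \'etale cover, $V$ is an orthogonal sum of subrepresentations $V'$, of dimension $2g'$, each of which has one of the following types.
\begin{itemize}
\item[(a)] $\sd(V')\le M(g')-1$.
\item[(b)] $V'$ has Zariski dense monodromy in $\Sp(V')$, is not of Hodge type, and $\sd(V')\le g'$.
\item[(c)] $\sd(V')=M(g')=m(g')$. The monodromy group is as in $(*)$ with $k=2$ and $g'=2n$, and $V'_\RR$ is the sum of the standard representations of its two real factors.
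\end{itemize}
\end{prop}
\begin{proof}
Let $G$ be the connected monodromy group, with $\QQ$-simple factors $G_j$. Isogenies preserve commensurability classes of arithmetic groups \cite{Bor}. So, on a finite \'etale cover, $\rho$ is a product of Zariski dense representations $\rho_j$ in arithmetic subgroups of the $G_j$. Let $d_j$ be the dimension of the projective manifold attached to $\rho_j$ by Theorem \ref{t:CCE}. The Shafarevich dimension of a summand of $V$ is at most the sum of the $d_j$ over the factors acting on it.

\emph{Step 1: the moment map.}
Define $\mu=(\mu_j):V\to\fg^*\cong\bigoplus\fg_j$ by $\mu(v)(z)=\frac12\psi(zv,v)$. Each $\mu_j$ is nonzero and equivariant. Let $2\gamma_j$ be the largest dimension of an orbit in $\mu_j(V_\CC)$. A general rational $v$ realizes all these maxima, so $\gamma_j\ge c(G_j)$. By Theorem \ref{t:simple}, \eqref{e:c} and Proposition \ref{p:compact}, we have $d_j\le M(\gamma_j)$, unless $G_j$ and $\mu_j(v)$ are as in $(*)$.

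\emph{Step 2: the factors satisfying $(*)$ split off.}
Consider one complex factor $\SL_n$ of such a $G_j$. All orbits in the image of its moment map have dimension at most $2(n-1)$. As $n\ge4$, every semisimple element of this image has an eigenvalue of multiplicity at least $n-1$.

Let $\chi\ne0$ be a weight of $V_\CC$, and let $v_\pm$ have weights $\pm\chi$ and $\psi(v_+,v_-)=1$. Since $2\chi$ is not a root, $v_++v_-$ has moment $\chi$. So all weights are multiples of the standard weights $\varepsilon_i$. For $a\ge2$, the representation of highest weight $a\varepsilon_1$ has the weight $(a-1)\varepsilon_1+\varepsilon_2$, which is excluded. Thus the nontrivial part of $V_\CC$ is $(W\oplus W^*)^{\oplus b}$, with $W$ standard. If $b\ge2$, the traceless part of $\operatorname{diag}(1,1,0,\dots,0)$ is a moment. Hence $b=1$.

The commutant of $\SL_n$ on $W\oplus W^*$ is abelian, so all other simple factors act trivially there. Therefore $V'=\fg_jV$ is an orthogonal summand with $g'=kn$. Only $G_j$ acts on it, and $G_j$ acts trivially on its complement. Since $d_j\le(k-1)q(n)$, Lemma \ref{l:num}(b) shows that $V'$ has type (a) or (c).

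\emph{Step 3: the remaining factors.}
We may now assume that no factor satisfies $(*)$, and that $\dim V=2g>0$. The orbit $G\mu(v)=\prod G_j\mu_j(v)$ is the image of $Gv$, so $\sum\gamma_j\le g$. If $\sum\gamma_j\le g-1$, then $\sum d_j\le M(g-1)\le M(g)-1$, and $V$ has type (a).

If $\sum\gamma_j=g$, then $G_\CC v$ is dense in $V_\CC$. All invariant polynomials on $V$ are then constant, so $\mu(v)$ is nilpotent and every $G_j$ is isotropic. Theorem \ref{t:simple} gives $d_j\le c(G_j)\le\gamma_j$. So $V$ has type (a), unless $d_j=\gamma_j$ for all $j$.

In that case every factor falls under Theorem \ref{t:simple}(i), and by \eqref{e:c} it is geometrically simple of rank $\gamma_j$. So $G$ has rank $g$. The closed root subsystems of full rank in $C_g$ are the sums of systems of type $C$. Hence $G=\prod\Sp(\fg_jV)$, and each $\fg_jV$ has type (b).
\end{proof}

\subsection{Proofs of the main results}

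\begin{proof}[Proof of Theorem \ref{B}]
We first reduce to semisimple monodromy groups. On a finite \'etale cover, the Zariski closure of the image of $\rho$ is connected. Its projection to a rational Levi subgroup is a homotopy equivalence on real points, and preserves integrality \cite{Bor}. Composing $\rho$ with it does not change the Chern classes, so we may assume that the closure is reductive.

On a further cover, $\rho$ is the product of an integral Zariski dense representation in the derived group and a representation with free abelian image in the identity component of the real center. The latter deforms to the trivial representation, so it can be dropped.

Now apply Proposition \ref{p:decomp}. For each summand, the tautological classes of degree larger than $m(g')$ vanish. In types (a) and (c) this holds because $\sd(V')\le m(g')$. In type (b) it holds by Theorem \ref{A}. The Whitney formula and the superadditivity of $m$ conclude the proof.
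\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Proposition \ref{p:decomp} and Lemma \ref{l:num}(a) give $\sd(\rho)\le M(g)$. If $\rho$ is of Hodge type, there are no summands of type (b), so $\sd(\rho)\le m(g)$. If $\rho$ is Zariski dense, Theorems \ref{t:CCE} and \ref{t:simple} give $\sd(\rho)\le g$, and $\sd(\rho)\le g-1$ if it is also of Hodge type.

The bounds in (ii) are attained by resolutions of level covers of the compact subvarieties constructed in \cite{GMST}. These also attain $M(g)$ for even $g\ge16$. Next, let $C$ be a curve of genus two. Its fundamental group surjects onto a free subgroup of rank two and finite index in $\SL_2(\ZZ)$. Products of big representations are big, so $C^g$ attains $M(g)$ for $g\le17$. For odd $g\ge19$, we take the product of $C$ with the example for $g-1$.

For (iii), equality forces $\sd(V')=M(g')$ for every summand, and $\sum M(g')=M(g)>g$. So some summand has $M(g')>g'$, and it must have type (c). By Lemma \ref{l:num}(a) we have $g-g'\le1$. Both numbers are even, so $V'=V$.

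Exactly one real factor of the monodromy group is non-compact. On the standard representation of each factor, $\psi$ is the imaginary part of an invariant Hermitian form. So there is an equivariant totally geodesic embedding $\cD\to\cH_g$, holomorphic or antiholomorphic. Its image in $\cA_g$ is compact of dimension $m(g)$. Theorem \ref{t:simple}(iii) gives a holomorphic surjection onto a smooth quotient $\Gamma\backslash\cD$ from a modification of a finite \'etale cover of $X$. This map descends along the modification, because $\cD$ is a bounded domain. Since $\cH_g$ is contractible, the resulting map to $\cA_g$ is homotopic to the given one.
\end{proof}

\end{document}
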